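\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\bd}{\boldsymbol}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\title{Strong limits and outliers of Kikuchi matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bandeira, Kunisky, Nizi\'c-Nikolac, Pesenti and Wang proved that dense random Kikuchi matrices converge weakly to sums of $\Gamma$-independent semicircular elements, and asked when the convergence is strong. We show that, for all fixed parameters, tuples of Kikuchi matrices converge strongly to explicit operators on a space of hypergraphs. These operators can be larger than the $\Gamma$-independent limit. At level $\ell$ and tensor order $2r$, the limiting norm has order $\max\{1,\sqrt\ell/r^{3/4}\}$, while the limiting spectral distribution ends at order $\max\{1,\sqrt\ell/r\}$. Outliers occur for every $r\ge2$ once $\ell$ is large. We also prove the conjecture of those authors that tuples of directed Kikuchi matrices converge strongly, in a double limit, to the $q$-Gaussian system.
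\end{abstract}

\section{Introduction}

The Kikuchi matrix method replaces a tensor of order $2r$ by a matrix indexed by sets of size $\ell$. Its guarantees depend on the norm of the matrix obtained from pure noise. In this paper, we identify the limit of that norm, and of the norm of every polynomial in independent copies of the matrix.

Let $1\le r\le\ell\le n-r$ and $d_n=\binom\ell r\binom{n-\ell}r$. The \emph{Kikuchi matrix} $Y_n$ and the \emph{directed Kikuchi matrix} $X_n$ are indexed by $U,V\in\binom{[n]}\ell$. Their entries vanish unless $|U\triangle V|=2r$, in which case
\[
Y_n[U,V]=d_n^{-1/2}g_{U\triangle V}\,,\qquad X_n[U,V]=d_n^{-1/2}g_{U\setminus V,\,V\setminus U}\,.
\]
The $g_I$ are independent standard real Gaussians. The $g_{H,T}$ are standard complex Gaussians, independent apart from the constraint $g_{T,H}=\overline{g_{H,T}}$. We write $\bd Y_n$ and $\bd X_n$ for $k$-tuples of independent copies. Throughout,
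\[
N=\binom\ell r\,,\qquad m=\frac\ell r\,,\qquad q_\ell=\binom{\ell-r}r\Big/\binom\ell r\,.
\]
The letter $C$ and the symbols $\lesssim,\gtrsim,\asymp$ refer to universal constants.

\paragraph{Prior work.}
The matrix $Y_n$ is the noise term in spectral algorithms for tensor PCA~\cite{WEM,Has}, which detect a signal once its strength exceeds a constant multiple of $\|Y_n\|/\sqrt{d_n}$. For $\ell<2r$, intrinsic freeness gives $\|Y_n\|\to2$~\cite{BBvH,BCSvH}. Kothari and Xu~\cite{KX} showed that $\|Y_n\|$ has order $\sqrt\ell$ up to factors depending on $r$. Schmidhuber and Hastings~\cite{SH} obtained bounds without logarithmic loss for sparse analogues.

Our starting point is the work of Bandeira, Kunisky, Nizi\'c-Nikolac, Pesenti and Wang~\cite{Kik}. They found the weak limit $\bd\Sigma$ of both $\bd Y_n$ and $\bd X_n$ (see Section~\ref{sec:systems}), and proved that for fixed $\ell,r$, with high probability,
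\begin{equation}\label{eq:gap}
\max\{1,\sqrt\ell/r\}\asymp\|\Sigma\|\le\|Y_n\|+o(1)\lesssim\sqrt{\ell/r}\,.
\end{equation}
For a single directed matrix they proved $\|X_n\|\to\|\Sigma\|$. They asked when $\bd Y_n$ converges strongly to $\bd\Sigma$, and in particular when $\|Y_n\|\to\|\Sigma\|$.

\paragraph{Weak and strong convergence.}
We use the conventions of~\cite{Kik}. Random matrices $\bd W_n$ converge \emph{weakly} to operators $\bd\cW$ with a state $\tau$ if $\tr P(\bd W_n)\to\tau(P(\bd\cW))$ in probability for every noncommutative polynomial $P$. Here $\tr$ is the normalized trace. They converge \emph{strongly} if also $\|P(\bd W_n)\|\to\|P(\bd\cW)\|$ in probability for every $P$. The state is not required to be faithful.

\paragraph{Configuration operators.}
Our limits act on functions of finite hypergraphs with vertices in $[0,1]$. There is an undirected and a directed version.

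\begin{definition}\label{def:conf}
An \emph{undirected edge} is a $2r$-subset of $[0,1]$ with a color in $[k]$. A \emph{directed edge} $e$ is in addition split into a \emph{head} $H(e)$ and a \emph{tail} $T(e)$ of size $r$. A \emph{configuration} $c=(E,U)$ consists of a finite multiset $E$ of edges and an $\ell$-subset $U=U(c)$ of $[0,1]$. Its \emph{size} is $|E|$, and its \emph{vertices} are the points of $U$ and of its edges.

Let $T\subseteq U$ be an $r$-set and let $H$ be an $r$-set containing no vertex of $c$. Given a color, they form an edge $e$ on $H\cup T$ with head $H$ and tail $T$ (the undirected version then forgets the splitting). The \emph{extension} $c+e$ is $(E+e,(U\setminus T)\cup H)$. If $w=c+e$, we call $e$ \emph{removable} in $w$ and write $c=w-e$. Let $R(w)$ be the set of removable edges of $w$, and $R_i(w)$ those of color $i$.
\end{definition}

Thus an undirected edge $e$ is removable when $e\cap U$ has size $r$ and meets no other edge. For a directed edge one also needs $e\cap U=H(e)$. A second copy of $e$ always counts as another edge.

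\begin{definition}\label{def:limit}
Define a measure $\mu$ on configurations by
\[
\int F\,d\mu=\sum_{p\ge0}\sum_{v\ge\ell}\frac{(r!/N)^p}{p!\,v!}\int_{[0,1]^v}\ \sum_{(U;e_1,\dots,e_p)}F(\{e_1,\dots,e_p\},U)\,dx\,,
\]
where the inner sum is over tuples with vertex set exactly $\{x_1,\dots,x_v\}$. On $L^2(\mu)$, let
\[
(A_if)(w)=\sum_{e\in R_i(w)}f(w-e)\,,\qquad i\in[k]\,.
\]
We denote $A_i+A_i^*$ by $\cY_i$ in the undirected version and by $\cX_i$ in the directed version. The state is $\langle\Omega,\cdot\,\Omega\rangle$, where $\Omega$ is the normalized indicator of the configurations of size $0$.
\end{definition}

\subsection{Our results}

\paragraph{The strong limit.}
The first result upgrades the weak convergence theorem \cite[Theorem~1.5]{Kik} to strong convergence, for all parameters.

\begin{theorem}\label{thm:strong}
Fix $k\ge1$ and $1\le r\le\ell$. As $n\to\infty$, $\bd Y_n$ converges strongly to $\bd\cY$ and $\bd X_n$ converges strongly to $\bd\cX$. Both limits have the same joint moments as $\bd\Sigma$.
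\end{theorem}

In particular, $\|Y_n\|$ converges in probability to $\rho(\ell,r):=\|\cY_1\|$, computed with $k=1$. The second result closes the gap in~\eqref{eq:gap}. Neither side of that estimate is tight.

\begin{theorem}\label{thm:norm}
For all $1\le r\le\ell$,
\[
\rho(\ell,r)\asymp\max\Big\{1,\frac{\sqrt\ell}{r^{3/4}}\Big\}\,.
\]
Moreover, for every $n\ge4r\ell$, with probability at least $1-1/n$,
\[
\|Y_n\|\lesssim\max\Big\{1,\frac{\sqrt\ell}{r^{3/4}}\Big\}+\frac{r\ell\log(en/\ell)}{\sqrt n}\,.
\]
\end{theorem}

The last term can be dropped when $\ell\lesssim n/(r^{7/2}\log^2(2r))$. For bounded $r$ this range is linear in $n$. For quickly growing $r$ it is smaller than the range $\ell\lesssim n/(r^2\log^2n)$ of \cite[Theorem~1.6]{Kik}.

The exponent $3/4$ has a simple source. Take a random configuration of about $\ell/r$ edges in which each vertex lies in two of the sets $U,e_1,e_2,\dots$. Then $|e\cap U|$ is roughly binomial with mean $r$, so it equals $r$ for a fraction of order $r^{-1/2}$ of the edges. This gives about $\ell/r^{3/2}$ removable edges, and the norm is the square root of that number.

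\paragraph{Outliers.}
We next compare the strong limit with $\bd\Sigma$.

\begin{theorem}\label{thm:outliers}
\begin{enumerate}
\item If $r=1$, then $\rho(\ell,r)=\|\Sigma\|$ for all $\ell$. For every fixed $r\ge2$, we have $\liminf_{\ell\to\infty}\rho(\ell,r)/\|\Sigma\|>1$.
\item The tuple $\bd Y_n$ converges strongly to $\bd\Sigma$ for every $k$ if and only if $\ell<2r$.
\end{enumerate}
\end{theorem}

The new content lies in the negative statements, since the case $\ell<2r$ is within the scope of~\cite{BBvH,BCSvH}. We do not list all pairs $(\ell,r)$ with $\rho(\ell,r)=\|\Sigma\|$. Theorem~\ref{thm:strong} reduces that problem to a deterministic one.

\paragraph{The $q$-Gaussian limit.}
The last result was proved for $k=1$ in \cite[Theorem~1.8]{Kik} and conjectured there for all $k$.

\begin{theorem}\label{thm:q}
Fix $k\ge1$ and $\alpha>0$. Let $n\to\infty$, and then let $\ell\to\infty$ with $r^2/\ell\to\alpha$. In this double limit, $\bd X_n$ converges strongly to the $e^{-\alpha}$-Gaussian system with $k$ variables.
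\end{theorem}

The undirected analogue is false even for $k=1$. In this regime Theorem~\ref{thm:norm} gives $\rho(\ell,r)\to\infty$.

\subsection{Connections and broader context}

\paragraph{Equivalent operators.}
Following~\cite{Fock}, we let a Gaussian matrix act on vectors of Hermite polynomials. That paper uses the representation for upper bounds. We take its limit as $n\to\infty$ and use it for lower bounds as well. Our test vectors are sums over diagrams, in the spirit of graph matrices and tensor networks~\cite{AMP,KMW}. A strong limit that differs from the weak limit was also found recently for a permutation model~\cite{DRBM}.

\paragraph{Matrix models for $q$-Gaussian systems.}
Caspers and Chen~\cite{CC} constructed strong matrix models for $|q|<\sqrt2-1$, and Davis~\cite{Dav} did so for all $|q|<1$. So the existence of such models is known; Theorem~\ref{thm:q} shows that directed Kikuchi matrices are one. We follow the plan of~\cite{CC}, which is to verify the $q$-commutation relations up to a small error in norm and then pass to an exact representation.

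Two further steps are needed. The error estimate of~\cite{CC}, an eigenvalue bound times a clique number, does not tend to zero for Kneser graphs. The plan also requires the Fock representation of the universal $C^*$-algebra of the relations to be faithful. This was proved for $|q|<\sqrt2-1$ in~\cite{JSW}, and is described as open for general $q$ in~\cite{Kuz,CC}. We prove it for all $|q|<1$ in Proposition~\ref{prop:faithful}.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} collects preliminaries. Sections~\ref{sec:strong}, \ref{sec:norm}, \ref{sec:outliers} and~\ref{sec:q} prove Theorems~\ref{thm:strong}, \ref{thm:norm}, \ref{thm:outliers} and~\ref{thm:q}, respectively.

\section{Preliminaries}\label{sec:prelim}

\subsection{$\Gamma$-independent and $q$-Gaussian systems}\label{sec:systems}

The weak limit in~\cite{Kik} is $\Sigma_i=N^{-1/2}\sum_{a\in\binom{[\ell]}r}(L_{i,a}+L_{i,a}^*)$, with the vacuum state $\tau$. The $L_{i,a}$ are the creation operators of a trace monoid. They satisfy
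\begin{equation}\label{eq:toeplitz}
L_{i,a}^*L_{j,b}=\one\{(i,a)=(j,b)\}\,I+\one\{a\cap b=\varnothing\}\,L_{j,b}L_{i,a}^*\,.
\end{equation}

For $|q|<1$, the $q$-Fock space~\cite{BS91} is $\bigoplus_{p\ge0}\cF_p$, where $\cF_p$ is $(\C^k)^{\otimes p}$ with the $q$-inner product. The operator $l_i$ tensors on the left by the basis vector $\epsilon_i$. These operators are bounded, each $l_i^*$ vanishes on $\cF_0$, and
\begin{equation}\label{eq:qccr}
l_i^*l_j=\delta_{ij}I+q\,l_jl_i^*\,.
\end{equation}
The \emph{$q$-Gaussian system} is $S_i=l_i+l_i^*$. The vacuum states are faithful on the $C^*$-algebras generated by $\bd\Sigma$ and by $\bd S$~\cite{BS94}. Hence $\|Z\|=\lim_t\tau((Z^*Z)^t)^{1/2t}$ in these algebras.

\begin{lemma}[{\cite[Theorem~3.2 and its proof, Lemma~6.4, Proposition~6.6, Section~6.3]{Kik}}]\label{lem:known}
\leavevmode
\begin{enumerate}
\item Both $\tr P(\bd Y_n)$ and $\tr P(\bd X_n)$ tend to $\tau(P(\bd\Sigma))$, in probability and in expectation.
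\item If $\ell\to\infty$ and $r^2/\ell\to\alpha>0$, then $q_\ell\to e^{-\alpha}$, and the moments of $\bd\Sigma$ tend to those of the $e^{-\alpha}$-Gaussian system.
\item If $\ell>2r$, then $\|\Sigma\|^2\le\frac4{1-q_\ell}\big(1+\frac{r-1}{\ell-1}\big)$.
\end{enumerate}
\end{lemma}

\subsection{Random extensions}

A \emph{random extension} $c+e$ of color $i$ has a uniform tail in $\binom{U(c)}r$ and a head made of $r$ independent uniform points of $[0,1]$. We write $\E_i$ for the expectation over it.

\begin{lemma}\label{lem:exchange}
For every nonnegative measurable $F$,
\begin{equation}\label{eq:exchange}
\int\sum_{e\in R_i(w)}F(w,e)\,d\mu(w)=\int\E_iF(c+e,e)\,d\mu(c)\,.
\end{equation}
Consequently $\|A_i\|^2\le m$ and $(A_i^*f)(c)=\E_if(c+e)$.
\end{lemma}

\begin{proof}
Consider the terms on the left with $p+1$ edges and $v+r$ vertices. By symmetry, we may take $e$ to be the last edge and $e\cap U$ to be the last $r$ coordinates, at the cost of a factor $(p+1)\binom{v+r}r$. What remains is a tuple of $p$ edges on the first $v$ coordinates, together with one of $N$ tails. The identity follows from
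\[
\frac{(r!/N)^{p+1}}{(p+1)!\,(v+r)!}\,(p+1)\binom{v+r}r N=\frac{(r!/N)^p}{p!\,v!}\,.
\]
The sets $e\cap U$ for $e\in R(w)$ are disjoint, so $|R(w)|\le m$. Cauchy--Schwarz and~\eqref{eq:exchange} give $\|A_if\|^2\le m\|f\|^2$. The formula for $A_i^*$ is another instance of~\eqref{eq:exchange}.
\end{proof}

\section{Strong Convergence of Kikuchi Matrices}\label{sec:strong}

In this section we prove Theorem~\ref{thm:strong}. Let $(\bd W_n,\bd\cW)$ stand for either $(\bd Y_n,\bd\cY)$ or $(\bd X_n,\bd\cX)$.

Define \emph{discrete} edges and configurations by using $[n]$ in place of $[0,1]$. The Gaussians in $\bd W_n$ are indexed by the discrete edges. Let $e^*$ be $e$ with head and tail exchanged, with $e^*=e$ in the undirected version. Products of normalized real or complex Hermite polynomials~\cite{Jan} form an orthonormal family $(h_E)$ indexed by multisets of edges. They satisfy $h_\varnothing=1$, $\deg h_E=|E|$ and
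\[
g_eh_E=\sqrt{E(e)+1}\;h_{E+e}+\sqrt{E(e^*)}\;h_{E-e^*}\,,
\]
where $E(e)$ is the multiplicity of $e$. For $c=(E,U)$, let $\delta_c$ be the random vector with entry $h_E$ at $U$ and zeros elsewhere. These vectors are orthonormal for $\E\langle\cdot,\cdot\rangle$. Multiplication by $W_{n,i}$ acts on their span as $\widehat W_i=B_i+B_i^*$, where
\[
B_i\delta_{(E,U)}=d_n^{-1/2}\sum_{T\in\binom Ur}\ \sum_{H\in\binom{[n]\setminus U}r}\sqrt{E(e)+1}\;\delta_{(E+e,\,U\triangle e)}
\]
and $e$ is the edge of color $i$ formed from $H$ and $T$. Let $B_i^\circ$ keep only the terms in which $H$ meets no edge of $E$. These are the discrete extensions. Let $\Pi_p$ project onto configurations of size at most $p$.

Divide $[0,1]$ into $n$ equal intervals, labeled by $[n]$. The \emph{cell} $[c]$ of a discrete configuration $c$ consists of the configurations obtained by replacing each vertex of $c$ by a point of its interval. If $c$ has size $p$ and $v$ vertices, then
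\begin{equation}\label{eq:cell}
\mu([c])=\frac{(r!/N)^p\,n^{-v}}{\prod_eE(e)!}\,.
\end{equation}
Cells are disjoint, so $J\delta_c=\mu([c])^{-1/2}\one_{[c]}$ defines an isometry into $L^2(\mu)$.

\begin{lemma}\label{lem:intertwine}
Let $n\ge4r\ell$, and let $\gamma>0$ be given by $\gamma^2=r!\binom{n-\ell}rn^{-r}\in[1-2r\ell/n,1]$. Then
\begin{enumerate}
\item $\|(B_i-B_i^\circ)\Pi_p\|^2\le2r^2p(p+1)/(n-\ell)$;
\item $A_i^*J=\gamma J(B_i^\circ)^*$, and so $\|B_i^\circ\|\le\sqrt2\,\|A_i\|$;
\item $\|(A_iJ-\gamma JB_i^\circ)\Pi_p\|^2\le\ell(\ell+2rp+r)/n$.
\end{enumerate}
\end{lemma}

\begin{proof}
A term of $B_i$ is determined by its target configuration and the edge $e$. The multiplicities in the target sum to at most $p+1$. By Cauchy--Schwarz, the square of the first norm is at most $p+1$ times the largest fraction of heads $H$ that meet an edge of $E$. This fraction is at most $2rp\cdot r/(n-\ell)$.

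Let $w$ be discrete. The function $A_i^*\one_{[w]}$ equals $r!/(Nn^r)$ on each cell $[w-e]$ with $e\in R_i(w)$, and vanishes elsewhere. By~\eqref{eq:cell}, $\mu([w])/\mu([w-e])=r!/(Nn^r)=\gamma^2/d_n$. This proves the second statement.

It follows that $JJ^*A_iJ=\gamma JB_i^\circ$. Since $A_iJf$ is constant on each cell, $(A_iJ-\gamma JB_i^\circ)f$ is its restriction to the configurations with two vertices in the same interval. Starting from a cell of size at most $p$, a random extension creates such a pair with probability at most $r(\ell+2rp+r)/n$. Cauchy--Schwarz, the bound $|R|\le m$ and~\eqref{eq:exchange} give the third statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strong}]
Constants in this proof may depend on $k,\ell,r$ and the polynomial. Lemma~\ref{lem:intertwine} gives $\|(\cW_iJ-J\widehat W_i)\Pi_p\|=O(p/\sqrt n)$ for $p\ge1$. Each $\widehat W_i$ increases size by at most one. Telescoping over the letters of each monomial, we get
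\begin{equation}\label{eq:poly}
\big\|\big(P(\bd\cW)J-JP(\widehat{\bd W})\big)\Pi_p\big\|\longrightarrow0\qquad\text{whenever }p=o(\sqrt n)\,.
\end{equation}
Also, $JJ^*F\to F$ for every $F\in L^2(\mu)$ supported on bounded sizes. This is the usual approximation by step functions on finitely many cubes.

\emph{Moments.} The symmetric difference of $U$ and all edges of $E$ is preserved by $B_i$ and $B_i^*$, so $\E P(\bd W_n)$ is diagonal. The vector $J^*\Omega$ is a multiple of $\sum_U\delta_{(\varnothing,U)}$, and its norm tends to $1$. By~\eqref{eq:poly}, $\E\tr P(\bd W_n)\to\langle\Omega,P(\bd\cW)\Omega\rangle$. Lemma~\ref{lem:known} now gives weak convergence and the equality of moments.

\emph{Upper bound.} Let $Q=P^*P$ and $t=\lceil\log^2n\rceil$. Applying~\eqref{eq:poly} to $Q$ with $p=t\deg Q$,
\[
\E\|P(\bd W_n)\|^{2t}\le\E\Tr Q(\bd W_n)^t=\sum_U\big\langle\delta_{(\varnothing,U)},Q(\widehat{\bd W})^t\delta_{(\varnothing,U)}\big\rangle\le n^\ell\big(\|P(\bd\cW)\|^2+o(1)\big)^t\,.
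\]
Since $n^{\ell/t}\to1$, Markov's inequality gives $\|P(\bd W_n)\|\le\|P(\bd\cW)\|+\varepsilon$ with high probability, for every $\varepsilon>0$.

\emph{Lower bound.} Let $0<\lambda<\|P(\bd\cW)\|$. Choose a unit vector $F$, supported on bounded sizes, with $\|P(\bd\cW)F\|^2=\lambda^2+2\delta$ and $\delta>0$. The random vector $f=J^*F$ has polynomial entries of bounded degree, and $\E|f|^2\le1$. By~\eqref{eq:poly}, $\E|P(\bd W_n)f|^2\to\lambda^2+2\delta$. Gaussian hypercontractivity~\cite{Jan}, applied entrywise and combined with Minkowski's inequality, gives $\E|P(\bd W_n)f|^4=O(1)$. Let $G$ be the event $\|P(\bd W_n)\|>\lambda$. For large $n$,
\[
\delta\le\E\big[|P(\bd W_n)f|^2\one_G\big]=O\big(\Pr(G)^{1/2}\big)\,.
\]
So $\Pr(G)$ is bounded away from $0$. By the upper bound, so is the probability of $G'=G\cap\{\max_i\|W_{n,i}\|\le3\sqrt m\}$.

It remains to raise this probability to $1-o(1)$. Group the entries of $W_{n,i}$ by $K=U\cap V$, and write $g_{H,T}$ for the Gaussian at $(K\cup H,K\cup T)$. Each $U$ contains $N$ sets $K$ of size $\ell-r$. For unit vectors $x,y$, Cauchy--Schwarz therefore gives
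\[
|\langle x,W_{n,i}y\rangle|\le d_n^{-1/2}\sum_K\sum_{H,T}|g_{H,T}|\,|x_{K\cup H}|\,|y_{K\cup T}|\le Nd_n^{-1/2}\Big(\sum_{H,T}|g_{H,T}|^2\Big)^{1/2}.
\]
Thus $\bd W_n$ is an $O(n^{-r/2})$-Lipschitz function, in operator norm, of the underlying standard Gaussian vector. By the Gaussian isoperimetric inequality, that vector lies within distance $\log n$ of $G'$ with high probability. When it does, $\|P(\bd W_n)\|\ge\lambda-o(1)$.
\end{proof}

Equality of moments and faithfulness of the state of $\bd\Sigma$ imply
\begin{equation}\label{eq:dominates}
\|P(\bd\cW)\|\ge\|P(\bd\Sigma)\|\qquad\text{for every }P\,.
\end{equation}

\section{Norm of the Limit Operator}\label{sec:norm}

In this section we prove Theorem~\ref{thm:norm}. We work in the undirected version with $k=1$ and write $A=A_1$. The two main estimates are as follows.

\begin{proposition}\label{prop:upper}
$\|A\|^2\lesssim1+m/\sqrt r$.
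\end{proposition}

\begin{proposition}\label{prop:lower}
If $m\ge10\sqrt r$, then $\rho(\ell,r)^2\ge m/(7\sqrt r)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:norm} from Propositions~\ref{prop:upper} and~\ref{prop:lower}]
The first statement follows from $1\le\rho(\ell,r)\le2\|A\|$ and $m/\sqrt r=\ell/r^{3/2}$. For the second, let $p=\lceil\ell\log(en/\ell)\rceil$, so that $\binom n\ell\le e^p$ and $n\le e^p$. Then
\[
\E\Tr Y_n^{2p}=\sum_U\|\widehat W_1^p\delta_{(\varnothing,U)}\|^2\le e^p\,(2\|B_1\Pi_p\|)^{2p}\,.
\]
By Markov's inequality, $\|Y_n\|\le2e\|B_1\Pi_p\|$ with probability at least $1-1/n$. Lemma~\ref{lem:intertwine} gives $\|B_1\Pi_p\|\lesssim\|A\|+rp/\sqrt n$.
\end{proof}

\subsection{Upper bound}

A single configuration can have $\lfloor m\rfloor$ removable edges, so we examine many steps at once. By Lemma~\ref{lem:exchange} we may assume $m\ge4$. Let $t=\lfloor m/4\rfloor\ge m/8$. The operator $(A^*A)^t$ is self-adjoint and has a nonnegative kernel, so the Schur test gives
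\begin{equation}\label{eq:schur}
\|A\|^{2t}\le\sup_c\,\big((A^*A)^t\one\big)(c)\,.
\end{equation}
Fix $c=(E,U_0)$ and disjoint $r$-sets $H_1,\dots,H_t$ containing no vertex of $c$. A \emph{run} starts at $c$ and has $t$ steps. Step $s$ extends the configuration by an edge $e_s=H_s\cup T_s$, and then removes a removable edge $z_s$. The value $((A^*A)^t\one)(c)$ is $N^{-t}$ times the number of runs.

Call the edges of $E$ \emph{old} and $e_1,\dots,e_t$ \emph{new}. A \emph{schedule} $\bd z=(z_1,\dots,z_t)$ is a list of distinct edge names, where $z_s$ is old or one of $e_1,\dots,e_s$. It does not record the tails.

For each schedule we define a \emph{relaxed process}, in which vertices evolve independently. Give each vertex $t$ independent coins, each equal to $1$ with probability $1/m$. At step $s$, let $T_s$ be the set of vertices of $U_{s-1}$ whose $s$-th coin is $1$. Add the edge $e_s=H_s\cup T_s$, delete the edge $z_s$, and put
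\[
U_s'=U_{s-1}\triangle e_s\,,\qquad U_s=U_s'\triangle z_s\,.
\]
No constraint on sizes or removability is imposed. The \emph{baseline} is the outcome in which all coins are $0$.

We say that an edge $z$ \emph{owns} a vertex $u$ at time $s$ if, in the baseline, $u\in U_s$ and $z$ is the unique edge present after step $s$ that contains $u$. In that case $z$ keeps owning $u$ until $z$ is deleted. A \emph{witness} for step $s$ is a pair $(u,b)$ with $b\le s$ such that $z_s$ owns $u$ at time $b-1$ and $e_b$ is present after step $s$. The number $\nu_s$ of witnesses depends only on $z_1,\dots,z_s$.

\begin{lemma}\label{lem:fourier}
The number of runs with schedule $\bd z$ is at most $(CN)^t\prod_{s=1}^t(1+\nu_s/m)^{-1/2}$.
\end{lemma}

\begin{proof}
Let $\kappa=m^{-r}(1-1/m)^{\ell-r}$. Each run occurs in the relaxed process with probability $\kappa^t$, and $N\kappa\gtrsim r^{-1/2}$ by Stirling's formula. In a run, $|T_s|=|z_s\cap U_s'|=r$ for all $s$. It therefore suffices to show that these $2t$ equalities hold with probability at most $(C/\sqrt r)^t\prod_s(1+\nu_s/m)^{-1/2}$.

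For $\theta,\psi\in(\mathbb R/2\pi\mathbb Z)^t$, define the phase of a vertex $u$ by
\[
\zeta_u=\sum_{s=1}^t\big(\theta_s\one\{u\in T_s\}+\psi_s\one\{u\in z_s\cap U_s'\}\big)\,.
\]
It depends only on the coins of $u$. By Fourier inversion, the probability in question is at most $\int\prod_u|\E e^{\mathrm i\zeta_u}|\,d\theta\,d\psi$, with normalized Haar measure.

Let $\Delta_{u,b}$ be the phase of $u$ when only its $b$-th coin is $1$, minus its baseline phase. These two coin sequences have probability at least $3/(4m)$ and $3/4$. With $\zeta_u'$ an independent copy of $\zeta_u$, we have $|\E e^{\mathrm i\zeta_u}|^2=1-\E[1-\cos(\zeta_u-\zeta_u')]$. Hence
\begin{equation}\label{eq:char}
\prod_u|\E e^{\mathrm i\zeta_u}|\le\exp\Big(-\frac1{2m}\sum_{u,b}(1-\cos\Delta_{u,b})\Big)\,.
\end{equation}
We keep two kinds of terms in the sum.
\begin{itemize}
\item At least $\ell-2rt\ge\ell/2$ vertices of $U_0$ lie in no old edge of the schedule. For such $u$ and any $b$, we have $\Delta_{u,b}=\theta_b$. Indeed, the only deleted edge that can contain $u$ is $e_b$, and $u$ is outside the current set when $e_b$ is deleted.
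\item Let $(u,b)$ be a witness for $s$. In the baseline, the only contribution of $u$ from step $b$ onward is $\psi_s$. When only the $b$-th coin is $1$, the vertex $u$ joins $T_b$, is outside $U_s'$, and re-enters at the deletion of $z_s$. It then stays until $e_b$ is deleted. So $\Delta_{u,b}=\theta_b-\psi_s+\psi_{s'}$, where $e_b=z_{s'}$ with $s'>s$. The last term is absent if $e_b$ is never deleted.
\end{itemize}
No pair $(u,b)$ is used twice, because a vertex has at most one owner at a time, and vertices of the first kind are not owned by scheduled edges.

We use the estimate $\int e^{-a(1-\cos\phi)}d\phi\lesssim(1+a)^{-1/2}$ for $a\ge0$. Integrate in the order $\psi_1,\dots,\psi_t$. When we reach $\psi_s$, it appears only in the terms of the witnesses for $s$. By H\"older's inequality and translation invariance, the integral of their $\nu_s$ factors is at most $C(1+\nu_s/m)^{-1/2}$, whatever the other variables are. Finally, the terms of the first kind give a factor at most $e^{-r(1-\cos\theta_b)/4}$ for each $b$, whose integral is at most $C/\sqrt r$.
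\end{proof}

\begin{lemma}\label{lem:choices}
Fix $z_1,\dots,z_{s-1}$, of which $j-1$ are old. Sum $(1+\nu_s/m)^{-1/2}$ over the choices of $z_s$ that occur in some run with this beginning. The new edges contribute at most $1+m/\sqrt r$. The old edges contribute at most $6(m/\sqrt r)\sqrt{m/j}$.
\end{lemma}

\begin{proof}
Suppose $z_s=e_a$, and let $h$ be the number of edges $e_b$ with $a<b\le s$ that are still present. Each forms a witness with each vertex of $H_a$, so $\nu_s\ge rh$. Different choices of $a$ give different values of $h$. The total is at most $1+\sum_{h=1}^t\sqrt{m/(rh)}\le1+m/\sqrt r$.

Now suppose $z_s$ is old. We claim that it owns at least $r$ vertices at time $s-1$. For any vertex $u$, count the sets containing $u$ among the current set and the present edges. The parity of this count never changes, so it is the same in a run as in the baseline. In a run, each of the $r$ vertices $u\in z_s\cap U_s'$ lies in no other present edge, so its parity is even. In the baseline the same old edges are present, and new edges contain no vertex of $c$. Hence $z_s$ is the only edge containing $u$ after step $s-1$, and parity forces $u\in U_{s-1}$. This proves the claim.

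Let $\sigma_1<\dots<\sigma_{j-1}$ be the earlier steps that delete old edges, and let $\sigma_0=0$. An old edge can start to own a vertex only at these times. A vertex acquired at time $\sigma\ge1$ lies in $z_\sigma$. For an old choice $z$, let $i(z)$ be the largest $i\in[j]$ such that $z$ owns at least $r/2$ vertices at time $\sigma_{j-i}$. The claim shows that $i(z)$ exists.

Write $i=i(z)$. Of the steps in $(\sigma_{j-i},s]$, exactly $i$ delete old edges. So at least $i$ of the edges added in these steps are present after step $s$, and $\nu_s\ge ir/2$.

Different edges own disjoint sets. If $i(z)=j$, then $z$ owns at least $r/2$ vertices of $U_0$, so there are at most $2m$ such choices. If $i(z)\le h<j$, then $z$ owns more than $r/2$ vertices of $z_{\sigma_{j-h}}\cup\dots\cup z_{\sigma_{j-1}}$, so there are at most $4h$ such choices. Sorting the choices with $i(z)<j$ by $i(z)$, the $a$-th has $i(z)\ge a/4$. Since $j\le m/4$,
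\[
\sum_zi(z)^{-1/2}\le\frac{2m}{\sqrt j}+\sum_{a=1}^{4j}\frac2{\sqrt a}\le\frac{2m}{\sqrt j}+8\sqrt j\le\frac{4m}{\sqrt j}\,.
\]
Multiplying by $\sqrt{2m/r}$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
There are $2^t$ ways to decide which steps delete old edges. Fix one, with $h$ such steps, and apply Lemma~\ref{lem:choices} to $z_t,z_{t-1},\dots,z_1$ in turn. Note that $\prod_{j\le h}\sqrt{m/j}=\sqrt{m^h/h!}\le e^{m/2}\le e^{4t}$. Together with Lemma~\ref{lem:fourier} and~\eqref{eq:schur}, this gives $\|A\|^{2t}\le C^t(1+m/\sqrt r)^t$.
\end{proof}

\subsection{Lower bound}

Let $\cC_p$ be the set of configurations of size $p$ in which every vertex lies in exactly two of $U,e_1,\dots,e_p$, except that for odd $\ell$ one \emph{exceptional} vertex lies in $U$ only. These configurations correspond to loopless multigraphs with degrees $2\lfloor\ell/2\rfloor,2r,\dots,2r$. They exist when $p\ge2$ and $2rp\ge\ell$, and then $0<\mu(\cC_p)<\infty$.

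In $\cC_{p+1}$, an edge is removable exactly when $|e\cap U|=r$, and removing it leads to $\cC_p$. An extension of a configuration in $\cC_p$ lies in $\cC_{p+1}$ unless its tail contains the exceptional vertex.

Given positive weights $\omega_0,\dots,\omega_{2r}$, define
\[
f_p(c)=\one\{c\in\cC_p\}\prod_{e\in E}\omega_{|e\cap U|}\,,\qquad a_p=\frac{\langle f_{p+1},Af_p\rangle}{\|f_{p+1}\|\,\|f_p\|}\,.
\]
Testing $A+A^*$ on the sum of $f_p/\|f_p\|$ over $K\ge2$ consecutive sizes gives
\begin{equation}\label{eq:window}
\rho(\ell,r)\ge2(1-1/K)\min\{a_p,\dots,a_{p+K-2}\}\,.
\end{equation}

\begin{lemma}\label{lem:overlap}
Let $\E^{(p)}$ denote expectation over $c$ drawn proportionally to $f_p^2\mu$ and over a random extension $c+e$. Let $\xi=f_{p+1}(c+e)/f_p(c)$. Then
\[
a_p^2=\E^{(p+1)}|R(c)|\cdot\frac{(\E^{(p)}\xi)^2}{\E^{(p)}\xi^2}\,.
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:exchange} gives $\langle f_{p+1},Af_p\rangle=\|f_p\|^2\,\E^{(p)}\xi$ and $\|f_{p+1}\|^2\,\E^{(p+1)}|R(c)|=\|f_p\|^2\,\E^{(p)}\xi^2$.
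\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Take all weights equal to $1$ and $p=\lceil m\rceil$. The number of vertices is constant on $\cC_p$, so we may sample $(U;e_1,\dots,e_p)$ uniformly on a fixed vertex set. Let $\pi_j=\Pr(|e_1\cap U|=j)$. By Lemma~\ref{lem:overlap} and~\eqref{eq:window} with $K=2$,
\[
\rho(\ell,r)^2\ge a_{p-1}^2\ge(1-1/m)\,p\,\pi_r\,.
\]
It suffices to show $\pi_r\ge1/(6\sqrt r)$. We use a switching argument, as in~\cite{McK}.

From a tuple with $|e_1\cap U|=j$, choose $u\in e_1\cap U$, an index $i\ne1$ and $u'\in e_i\setminus(U\cup e_1)$. Exchange $u$ and $u'$ between $e_1$ and $e_i$. The result is a tuple of $\cC_p$ with $|e_1\cap U|=j-1$. There are $2rp-2\lfloor\ell/2\rfloor\in[\ell,\ell+2r]$ pairs $(i,u')$ with $u'\in e_i\setminus U$, and at most $4r$ of them have $u'\in e_1$. So the number of switchings is between $j(\ell-4r)$ and $j(\ell+2r)$.

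To reverse a switching, choose $u'\in e_1\setminus U$ and a non-exceptional $u\in U$ outside the two edges containing $u'$. The number of choices is between $(2r-j+1)(\ell-5r)$ and $(2r-j+1)\ell$. Since $m\ge10$, double counting gives
\[
e^{-12/m}\le\frac{j\,\pi_j}{(2r-j+1)\,\pi_{j-1}}\le e^{12/m}\,.
\]
Therefore $\pi_j\le\pi_r\binom{2r}j\binom{2r}r^{-1}e^{12|j-r|/m}$. Sum over $j$, using $\binom{2r}r\ge4^r/(2\sqrt r)$ and Hoeffding's lemma for the binomial distribution. This yields $1\le4\sqrt r\,e^{36r/m^2}\pi_r\le6\sqrt r\,\pi_r$.
\end{proof}

\section{Outliers of Kikuchi Matrices}\label{sec:outliers}

In this section we prove Theorem~\ref{thm:outliers}.

\subsection{A single matrix}

Theorem~\ref{thm:norm} already produces outliers when $r$ is large. To reach every $r\ge2$, we tune the weights in Lemma~\ref{lem:overlap}.

\begin{proposition}\label{prop:tilt}
Fix $r$ and a probability vector $(\pi_0,\dots,\pi_{2r})$ with positive entries and mean $\beta$. Then
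\[
\liminf_{\ell\to\infty}\frac{\rho(\ell,r)^2}{4\ell}\ge\Lambda(\pi):=\frac{\pi_r}\beta\left(\frac{\big(\sum_{j=1}^{2r}\sqrt{j(2r-j+1)\pi_j\pi_{j-1}}\big)^2}{\beta(2r-\beta)}\right)^r.
\]
\end{proposition}

\begin{proof}
Let $\omega_j^2=\pi_j/\binom{2r}j$ and $p=\ell/\beta+O(1)$. By~\eqref{eq:window} with $K$ arbitrarily large, it suffices to show that $a_p^2/\ell\to\Lambda(\pi)$.

Write $j_i=|e_i\cap U|$ and $x_{ii'}=|e_i\cap e_{i'}|$. On a fixed set of $v$ vertices, the number of tuples with these statistics is $v!/(\prod_ij_i!\prod_{i<i'}x_{ii'}!)$. Now consider perfect matchings on $p$ groups of points, of sizes $2r-j_i$. The number of matchings with $x_{ii'}$ pairs between groups $i$ and $i'$ is $\prod_i(2r-j_i)!/\prod_{i<i'}x_{ii'}!$. Hence, under $f_p^2\mu$, the probability of $(j_1,\dots,j_p)$ is proportional to
\[
\one\Big\{\sum_ij_i=2\lfloor\ell/2\rfloor\Big\}\cdot\prod_i\pi_{j_i}\cdot\Pr(\text{a uniform matching has no pair inside a group})\,.
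\]
The groups have bounded size and the number of points tends to infinity, so the last factor is bounded away from $0$~\cite{BC,Bol}. For independent $j_i$ with law $\pi$, the constraint on the sum has probability of order $p^{-1/2}$, by the local limit theorem. A fixed deviation of their empirical distribution from $\pi$ has exponentially small probability. So under $f_p^2\mu$ the empirical distribution tends to $\pi$ in probability. The same holds for $p+1$, whence $\E^{(p+1)}|R(c)|/\ell\to\pi_r/\beta$.

With probability tending to $1$, the $r$ vertices of a random tail lie in $r$ distinct edges. The values $j$ of these edges are asymptotically independent with law $j\pi_j/\beta$. The bounded variable $\xi$ is then $\omega_r$ times the product of the $r$ ratios $\omega_{j-1}/\omega_j$. Under this law, one ratio has mean $\beta^{-1}\sum_j\sqrt{j(2r-j+1)\pi_j\pi_{j-1}}$ and second moment $(2r-\beta)/\beta$. Lemma~\ref{lem:overlap} completes the proof.
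\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:outliers}, part 1]
For $r=1$, $\Sigma$ is a normalized sum of $\ell$ classically independent semicircular variables. Lemma~\ref{lem:exchange} and~\eqref{eq:dominates} give $2\sqrt\ell=\|\Sigma\|\le\rho(\ell,1)\le2\sqrt\ell$.

Fix $r\ge2$. As $1-q_\ell\sim r^2/\ell$, Lemma~\ref{lem:known} gives $\|\Sigma\|^2\le(4+o(1))\ell/r^2$. So we need a vector $\pi$ with $\Lambda(\pi)>r^{-2}$. For a binomial law, $\Lambda(\pi)=\pi_r/\beta$.
\begin{itemize}
\item For $r\ge4$, the law $\mathrm{Bin}(2r,1/2)$ gives $\Lambda>1/(2r^{3/2})\ge r^{-2}$.
\item For $r=3$, the law $\mathrm{Bin}(6,2/5)$ gives $\Lambda=0.1152>1/9$.
\item For $r=2$, take $\pi=(0.13,\,0.38,\,0.4,\,0.085,\,0.005)$, so that $\beta=1.455$. The sum of square roots is $\sqrt{0.1976}+\sqrt{0.912}+\sqrt{0.204}+\sqrt{0.0017}>1.892$, and $\Lambda>0.256>1/4$.\qedhere
\end{itemize}
\end{proof}

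\subsection{Tuples}

\begin{proof}[Proof of Theorem~\ref{thm:outliers}, part 2]
If $\ell<2r$, a configuration has at most one removable edge, so $A_i^*A_j=\delta_{ij}I$. Also $\bd\Sigma$ is a free semicircular system. Proposition~\ref{prop:faithful} below, with $q=0$, gives $\|P(\bd\cY)\|\le\|P(\bd\Sigma)\|$, and~\eqref{eq:dominates} gives equality.

Let $\ell\ge2r$ and $t=\lfloor m\rfloor+1$. Consider
\[
P=\sum_{i_1,\dots,i_t\in[k]}x_{i_1}\cdots x_{i_t}\,x_1^2\,x_{i_1}\cdots x_{i_t}\,.
\]
We show that $\|P(\bd\cY)\|\ge N^{-t-1}k^t$, while $\|P(\bd\Sigma)\|=O(k^{t-1/2})$ as $k\to\infty$. By Theorem~\ref{thm:strong}, this rules out strong convergence to $\bd\Sigma$ for large $k$.

Let $F$ be the indicator of the configurations that have a single edge $e_0$, of color $1$ and contained in $U$. Extend such a configuration by edges $e_1,\dots,e_{t+1}$ of colors $i_1,\dots,i_t,1$. With probability at least $N^{-t-1}$, the tail of $e_1$ lies in $e_0$ and each later tail is the previous head. We can then remove $e_0,e_1,\dots,e_t$ in this order, which leaves the single edge $e_{t+1}$ inside $U$. Hence, pointwise,
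\[
A_{i_1}^*\cdots A_{i_t}^*A_1^*A_1A_{i_1}\cdots A_{i_t}F\ge N^{-t-1}F\,.
\]
All other terms of $P(\bd\cY)F$ are nonnegative, which gives the lower bound.

For $\bd\Sigma$, the terms in which $1,i_1,\dots,i_t$ are not distinct contribute $O(k^{t-1})$. Expand the others in the operators $L_{i,a}$ and $L_{i,a}^*$. Fix the set $a$ and the presence of a star at each position; there are $O(1)$ such patterns. Use~\eqref{eq:toeplitz} to move all stars to the right. The reduction proceeds in the same way for all distinct colors. It ends in $0$ or in $L_wL_{w'}^*$, where $L_w$ and $L_{w'}$ are products of creation operators.

Suppose the result is nonzero and none of $i_1,\dots,i_t$ survives. Then the two letters of each color $i_s$ cancel, so they carry the same set $a_s$. Any two of these pairs cross, so a letter of one was commuted past a letter of the other. Thus $a_1,\dots,a_t$ are pairwise disjoint, contradicting $tr>\ell$.

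So in a nonzero result some $i_s$ survives. Taking adjoints if needed, assume that it occurs in $w$. Fix the other colors. For two values of $i_s$, the words $w$ agree up to the first letter of that color, and there $L_{i,a}^*L_{i',a}=0$. The corresponding contractions therefore have orthogonal ranges, and their sum over $i_s$ has norm at most $\sqrt k$. Summing over the other colors gives $O(k^{t-1/2})$.
\end{proof}

\section{Strong Convergence to the $q$-Gaussian System}\label{sec:q}

In this section we prove Theorem~\ref{thm:q}, working in the directed version. It follows from two propositions.

\begin{proposition}\label{prop:relation}
If $\ell\to\infty$ and $r^2/\ell\to\alpha>0$, then $\|A_i^*A_j-\delta_{ij}I-q_\ell A_jA_i^*\|\to0$ for all $i,j\in[k]$.
\end{proposition}

\begin{proposition}\label{prop:faithful}
Let $|q|<1$, and let $a_1,\dots,a_k$ be elements of a unital $C^*$-algebra that satisfy the relations~\eqref{eq:qccr}. Then $\|P(\bd a)\|\le\|P(\bd l)\|$ for every polynomial $P$ in $k$ variables and their adjoints.
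\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:q} from Propositions~\ref{prop:relation} and~\ref{prop:faithful}]
By Theorem~\ref{thm:strong} and Lemma~\ref{lem:known}, it suffices to show $\|P(\bd\cX)\|\to\|P(\bd S)\|$ as $\ell\to\infty$. Convergence of moments and faithfulness of the state of $\bd S$ give $\liminf\|P(\bd\cX)\|\ge\|P(\bd S)\|$.

Proposition~\ref{prop:relation} gives $(1-q_\ell)\|A_i\|^2\le1+o(1)$, so the $A_i$ are bounded uniformly in $\ell$. Consider the $C^*$-algebra of bounded sequences of operators indexed by $\ell$, modulo those tending to $0$ in norm. Its norm is the limit superior of the norms. The classes of the $A_i$ satisfy~\eqref{eq:qccr} with $q=e^{-\alpha}$. Proposition~\ref{prop:faithful} gives $\limsup\|P(\bd\cX)\|\le\|P(\bd S)\|$.
\end{proof}

\subsection{Approximate commutation relations}

Take $\ell>2r$ and set
\[
q=q_\ell\,,\qquad\eta=\tfrac12\min\{q,1-q\}\,,\qquad M=\lceil\sqrt m\,\rceil\,,\qquad\varepsilon=2e^{-2\eta^2M}\,.
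\]
A configuration can have about $m$ removable edges. We show that only $M/\eta$ of them matter.

Call an edge \emph{exposed} if its head lies in $U$ and meets no other edge. Removable edges are exposed. Let $x(c)\le m$ be the number of exposed edges. Then
\begin{equation}\label{eq:exposed}
x(c+e)=1+\big|\{e'\text{ exposed in }c:\ H(e')\cap T(e)=\varnothing\}\big|\,.
\end{equation}
Call $e\in R(w)$ \emph{unusual} if $x(w-e)\ge M$ and $|x(w)-1-q\,x(w-e)|>\eta\,x(w-e)$. Call it \emph{usual} otherwise.

For a random extension, the count in~\eqref{eq:exposed} is a sum of $x(c)$ indicators with mean $q$. They are decreasing functions of disjoint blocks of a sample without replacement, so they are negatively associated~\cite{JP}. Hoeffding's inequality holds for such variables~\cite{DR}. So for every $c$,
\begin{equation}\label{eq:unusual}
\Pr(e\text{ is unusual in }c+e)\le\varepsilon\,.
\end{equation}

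\begin{lemma}\label{lem:few}
Every configuration $c$ has a set $D(c)$ of at most $M/\eta$ exposed edges, such that:
\begin{enumerate}
\item if $e$ is usual in $w$, then $e\in D(w)$;
\item if $e\ne e'$ are both usual in $w$, then $e'\in D(w-e)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Say that an exposed edge $e$ \emph{hides} another edge $z$ if $H(z)$ meets $T(e)$, lies in $U\cup T(e)$, and meets no edge besides $e$ and $z$. A hidden edge is hidden by a unique edge and is not exposed. So the heads of hidden edges are pairwise disjoint. They lie in the set obtained from $U$ by deleting all exposed heads and inserting all exposed tails, which has at most $\ell$ elements. Hence at most $m$ edges are hidden.

Call an exposed edge \emph{heavy} if it hides at least $\eta M$ edges. There are at most $m/(\eta M)\le M/\eta$ heavy edges. Let $D(c)$ consist of all exposed edges if $x(c)\le M/\eta$, and of the heavy edges otherwise.

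Suppose $e$ is usual in $w$ and $x(w)>M$. Then $x(w-e)\ge M$ by~\eqref{eq:exposed}. The number of exposed edges of $w-e$ whose head meets $T(e)$ is
\[
x(w-e)-x(w)+1\ge(1-q-\eta)\,x(w-e)\ge\eta M\,.
\]
In $w$, the edge $e$ hides all of them, so $e$ is heavy. This proves the first property.

For the second, note that $e'$ is exposed in $w-e$, so we may assume $x(w-e)>M/\eta$. Since $e$ is usual, $x(w)\ge1+(q-\eta)\,x(w-e)>M$. So $e'$ is heavy in $w$. The edges hidden by $e'$ have heads disjoint from $e$, so $e'$ still hides them in $w-e$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:relation}]
Let $f,g\in L^2(\mu)$ be unit vectors. Then
\[
\langle A_ig,A_jf\rangle=\int\sum_{e\in R_i(w)}\ \sum_{e'\in R_j(w)}\overline{g(w-e)}\,f(w-e')\,d\mu(w)\,.
\]
By~\eqref{eq:exchange}, the terms with $e=e'$ give $\delta_{ij}\langle g,f\rangle$. We split the others according to whether the tails meet.

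\emph{Disjoint tails.} Here $e'$ is removable in $w-e$. The tails of $e$ and $e'$ are disjoint subsets of $U(b)$, where $b=w-e-e'$, and every such pair of subsets arises. For $T\in\binom{U(b)}r$, let $F_b(T)$ be the average of $f$ over the extensions of $b$ of color $i$ with tail $T$. Define $G_b(T)$ in the same way from $g$ and color $j$. Apply~\eqref{eq:exchange} twice. The contribution of these terms, minus $q\langle A_j^*g,A_i^*f\rangle$, is
\begin{equation}\label{eq:kneser}
\int\E_{T,T'}\Big[\big(\one\{T\cap T'=\varnothing\}-q\big)\,\overline{G_b(T')}\,F_b(T)\Big]\,d\mu(b)\,,
\end{equation}
where $T,T'$ are independent and uniform.

Whether an added edge is usual depends only on $b$ and its tail. Split $F_b=F_b'+F_b''$ into its restrictions to usual and unusual tails. Jensen's inequality and~\eqref{eq:exchange} give the first bound below, Lemma~\ref{lem:few} gives the second, and~\eqref{eq:unusual} gives the third:
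\[
\int\E|F_b|^2\,d\mu\le m\,,\qquad\int\E|F_b'|^2\,d\mu\le\frac M\eta\,,\qquad\E|F_b''|\le\big(\varepsilon\,\E|F_b|^2\big)^{1/2}.
\]
The same bounds hold for $G_b$. On functions of mean zero, the adjacency matrix of the Kneser graph has norm $\binom{\ell-r-1}{r-1}\le N/m$ \cite[Theorem~9.4.3]{GR}. So the part of~\eqref{eq:kneser} with $\overline{G_b'}F_b'$ is at most $M/(\eta m)$ in absolute value. The parts with $\overline{G_b''}F_b$ and $\overline{G_b'}F_b''$ are each at most $m\sqrt\varepsilon$.

\emph{Intersecting tails.} Consider any class of such triples $(w,e,e')$. By Cauchy--Schwarz and~\eqref{eq:exchange}, its contribution is at most $\sqrt{KK'}$, where
\[
K=\sup_c\ \E_i\big|\{e':(c+e,e,e')\text{ is in the class}\}\big|
\]
and $K'$ is defined with the roles of $e$ and $e'$ exchanged. If $e$ is unusual, then $K\le m\varepsilon$ and $K'\le m$. The case where $e'$ is unusual is symmetric.

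Suppose both are usual, and let $c=w-e$. Lemma~\ref{lem:few} gives $e'\in D(c)$. Since $T(e')$ is disjoint from $U(w)$, we have $T(e')\cap U(c)=T(e')\cap T(e)\ne\varnothing$. So $T(e)$ must contain a nonempty set determined by $c$ and $e'$, which happens with probability at most $r/\ell=1/m$. Hence $K\le M/(\eta m)$, and the same holds for $K'$.

Altogether,
\[
\|A_i^*A_j-\delta_{ij}I-qA_jA_i^*\|\le\frac{2M}{\eta m}+4m\sqrt\varepsilon\,.
\]
When $r^2/\ell\to\alpha>0$, we have $m\to\infty$ and $\eta$ stays bounded away from $0$. So the right side tends to $0$.
\end{proof}

\subsection{Faithfulness of the Fock representation}

We need one estimate of Dykema and Nica~\cite[Lemma~4.1]{DN} (see also \cite[Section~2]{Kuz}): there is $c_q>0$ such that $\sum_il_il_i^*\ge c_qI$ on $\cF_p$ for all $p\ge1$. Reversal of tensors is unitary, so the same holds for the right creation operators. Equivalently,
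\begin{equation}\label{eq:DN}
\text{the identity map }\cF_p\to\cF_{p-1}\otimes\C^k\text{ has norm at most }c_q^{-1/2}\,.
\end{equation}
The small term $q^p$ in the proof below is the one that makes left and right operators on the $q$-Fock space almost commute, a fact used in~\cite{Kuz}.

\begin{proof}[Proof of Proposition~\ref{prop:faithful}]
Call a polynomial \emph{balanced} if each monomial has equally many starred and unstarred letters. We first treat a self-adjoint balanced polynomial $Q$.

Let $\lambda$ be in the spectrum of $Q(\bd a)$. Evaluation at $\lambda$ is a state on the unital $C^*$-algebra generated by $Q(\bd a)$. Extend it to the whole algebra and pass to the GNS representation. We may thus assume that the $a_i$ act on a Hilbert space $\cK$, with $Q(\bd a)v=\lambda v$ for some $v\ne0$. We must show $|\lambda|\le\|Q(\bd l)\|$.

Define bounded maps $\Phi_p:\cF_p\otimes\cK\to\cK$ by
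\[
\Phi_p(\epsilon_{i_1}\otimes\dots\otimes\epsilon_{i_p}\otimes y)=a_{i_1}\cdots a_{i_p}y\,,
\]
with $\Phi_0=I$ and $\Phi_{-1}=0$. Since $\bd a$ and $\bd l$ both satisfy~\eqref{eq:qccr},
\begin{equation}\label{eq:push}
a_i\Phi_p=\Phi_{p+1}(l_i\otimes I)\,,\qquad a_i^*\Phi_p=\Phi_{p-1}(l_i^*\otimes I)+q^p\,\Phi_p(I\otimes a_i^*)\,.
\end{equation}
For $p\ge1$ we also have $\Phi_p=\Phi_{p-1}D_p$, where $D_p(\xi\otimes\epsilon_i\otimes y)=\xi\otimes a_iy$. By~\eqref{eq:DN}, $\sup_p\|D_p\|<\infty$. Let $v_p=\Phi_p^*v$. Then $v_0\ne0$, and $v_p=0$ implies $v_{p+1}=0$. There are two cases.
\begin{itemize}
\item Suppose $v_p\ne0$ for all $p$. Substitute $\Phi_p=\Phi_{p-1}D_p$ in the last term of~\eqref{eq:push}. Applying the result to each letter of $Q$ gives, for $p\ge\deg Q$,
\[
Q(\bd a)\Phi_p=\Phi_p\big(Q(\bd l)\otimes I+\Theta_p\big)\,,\qquad\|\Theta_p\|\to0\text{ as }p\to\infty\,.
\]
Take adjoints and apply them to $v$. We get $\lambda v_p=(Q(\bd l)\otimes I+\Theta_p^*)v_p$, so $|\lambda|\le\|Q(\bd l)\|+\|\Theta_p\|$. Now let $p\to\infty$.
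\item Otherwise, let $p$ be the last index with $v_p\ne0$. Expand $Q(\bd a)\Phi_p$ using~\eqref{eq:push} as written. Each use of the last term raises the final index by one. So
\[
Q(\bd a)\Phi_p=\Phi_p(Q(\bd l)\otimes I)+\sum_{s=1}^{\deg Q}\Phi_{p+s}\Theta_s'
\]
for some bounded operators $\Theta_s'$. Taking adjoints gives $\lambda v_p=(Q(\bd l)\otimes I)v_p$.
\end{itemize}
In both cases $|\lambda|\le\|Q(\bd l)\|$, so $\|Q(\bd a)\|\le\|Q(\bd l)\|$.

Now let $P$ be arbitrary, of degree $d$. Let $Q_t(\bd x)$ be the average of $(P^*P)^t(z\bd x)$ over the $(2dt+1)$-th roots of unity $z$. This polynomial is self-adjoint and balanced. Each term of the average is positive, so $(P^*P)^t(\bd a)\le(2dt+1)\,Q_t(\bd a)$. Multiplication by $z^p$ on $\cF_p$ conjugates $\bd l$ to $z\bd l$, so $\|Q_t(\bd l)\|\le\|P(\bd l)\|^{2t}$. Therefore
\[
\|P(\bd a)\|^{2t}\le(2dt+1)\,\|P(\bd l)\|^{2t}\,.
\]
Taking $2t$-th roots and letting $t\to\infty$ completes the proof.
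\end{proof}

\end{document}
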